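# Finite-time blow-up for the Soler model and other gauge-invariant nonlinear Dirac equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Dirac equation (Soler model) has smooth, compactly supported data that blow up in finite time. This holds in every space dimension $d\ge2$, for every mass and both signs of the coupling. The same holds for the Thirring model and the power nonlinearities. In the plane, every nonlinear two-component Dirac equation with a gauge-invariant polynomial Hamiltonian interaction admits blow-up. The data can be arbitrarily small in any Sobolev space below the scaling exponent.

## 1. Introduction

Let $\alpha_0,\dots,\alpha_d$ be Hermitian $n\times n$ matrices with $\alpha_j\alpha_l+\alpha_l\alpha_j=2\delta_{jl}$. We study

$$
i\partial_t\psi=-i\sum_{j=1}^d\alpha_j\partial_j\psi+\partial_{\bar\psi}W(\psi),\qquad \psi(t,x)\in\mathbb C^n,\tag{1}
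$$

where $W$ is a real-valued polynomial in $\psi,\bar\psi$ with $W(e^{i\phi}\psi)=W(\psi)$. The charge $\|\psi\|_{L^2}^2$ and the energy are conserved. The standard examples are $W=m\,\psi^*\alpha_0\psi+cW_1$, where $m\in\mathbb R$, $c\in\mathbb R\setminus\{0\}$, and $W_1$ is one of

$$
(\psi^*\alpha_0\psi)^{1+q/2},\qquad |\psi|^{q+2},\qquad |\psi|^4-\sum_{j=1}^d(\psi^*\alpha_j\psi)^2,\tag{2}
$$

with $q\ge2$ even. These are the Soler, power and Thirring nonlinearities.

Data in $C_c^\infty$ give a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, the solution is unbounded. Trapasso [T, Theorem 1.4] proved local well-posedness in modulation and Wiener amalgam spaces. We address the question whether the local solutions are global.

### Previous results

* For $d=1$, the cubic Thirring and Soler models are globally well posed for large data (Delgado [De], Huh [H]).
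* For $d=2,3$, the cubic Soler model is globally well posed for data small in the critical space $H^{(d-1)/2}$ (Bejenaru–Herr [BH], Bournaveas–Candy [BC]).
* Large global solutions are known for special data: near the Majorana condition (Candy–Herr [CH]), for certain data of large charge (Dong–Li–Zhao [DLZ]), and in the nonrelativistic regime (Candy–Herr–Nakanishi [CHN]).
* Blow-up is known for nonlinearities without gauge invariance (D'Ancona–Okamoto [DO]). Huh–Pelinovsky [HP] excluded bounded self-similar profiles for $d=1$.

See [HMM] for recent accounts. To my knowledge, finite-time blow-up was not known for any of the models (2), in any dimension.

### New results

**Theorem 1.** Let $d\ge2$. Suppose that a two-dimensional complex subspace $V\subset\mathbb C^n$ is invariant under $\alpha_1$, $\alpha_2$ and $\partial_{\bar\psi}W$, and that $W|_V$ has degree $q+2\ge4$. Put $s_c=d/2-1/q$. For every $\varepsilon\in(0,1]$ there is $\psi_0\in C_c^\infty(\mathbb R^d;\mathbb C^n)$ such that

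$$
T^*(\psi_0)\le\varepsilon,\qquad \|\psi_0\|_{H^s}\le C_s\,\varepsilon^{s_c-s}\quad\text{for all }s\ge0 .
$$

**Corollary 2.**

(a) If $d=n=2$, then (1) has global smooth solutions for all $C_c^\infty$ data if and only if it is linear.

(b) Each model (2) has $C_c^\infty$ data that blow up in finite time, for every $d\ge2$, $m\in\mathbb R$ and $c\ne0$. Such data are dense in $H^s$ for $0\le s<s_c$.

Part (a) includes the honeycomb model of Fefferman and Weinstein (see [HMM]). For the cubic Soler model, the results quoted above show that $d\ge2$ is necessary. They also show that the range $s<s_c$ is sharp for $d=2,3$. The spaces of [T, Theorem 1.4] embed in $L^\infty$, so that theorem cannot be made global for these models. We make no claim about the rate or the stability of the blow-up.

### The method

A wave of very high frequency moving along a light ray obeys an ODE $\dot z=-i(hz+b\bar z)$, with coefficients determined by the background solution. The antilinear term can amplify the wave at a rate independent of its frequency.

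We build solutions that amplify along four rays ending at the origin of spacetime. A tiny wave sent along these rays is amplified and then focuses. We design it so that it becomes a stronger amplifier along four other rays. The gains eventually exceed every power of the frequencies, so the initial perturbations are summable in $C^\infty$.

The difficulty is that errors could be amplified too. Two observations control them.

1. Inside a backward cone, the new wave lives in thin tubes. There a weighted energy estimate has the sharp growth rate, so errors grow no faster than the wave.
2. The new wave is large in $L^q_tL^\infty_x$ but perturbative in an estimate that loses derivatives. The loss is recovered from high-order bounds whose exponent does not depend on the order.

The strategy of layers that amplify one another is due to Córdoba and Martínez-Zoroa [CM], for forced fluid equations. Unforced versions appear in [O, Da, Z]. We also use Alinhac's ghost weight [A] and Klainerman's vector field method. Our focusing waves resemble Brittingham's focus wave modes [B].

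## 2. Preliminaries

Except in Section 3.2, we take $d=n=2$ and prescribe data at $t=-1$. After a unitary change of basis,

$$
\alpha_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \alpha_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$

The equation becomes

$$
L\psi=P(\psi),\qquad L=\partial_t+\alpha\cdot\nabla,\qquad P=-i\partial_{\bar\psi}W .
$$

Let $W_0$ be the top homogeneous part of $W$, of degree $q+2$. By gauge invariance, $q$ is even, $P(0)=0$ and $\operatorname{Re}\langle P(\psi),\psi\rangle=0$. Constants depend on $W$ only through $W_0$ and an upper bound for the coefficients of $W$.

### 2.1. Estimates in cones

For $0<R\le1$ let

$$
D_R=\{(t,x):-1\le t\le0,\ |x|\le R-t\}.
$$

Spatial norms at time $t$ are taken on the disc $|x|\le R-t$. For $\lambda\ge1/R$ put

$$
\|F\|_{H^a_\lambda}=\sum_{|\mu|\le a}\lambda^{1-|\mu|}\|\partial_x^\mu F\|_2,\qquad
\|F\|_{C^1_\lambda}=\|F\|_\infty+\lambda^{-1}\|\nabla F\|_\infty .
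$$

These are the usual norms of $F(\cdot/\lambda)$ on a disc of radius at least $1$. Extension operators and the Sobolev, interpolation and Moser inequalities therefore have uniform constants.

The flux through the side of $D_R$ has the favourable sign, so

$$
\|F(t)\|_2\le\|F(t_0)\|_2+\int_{t_0}^t\|LF\|_2\,dt'.\tag{3}
$$

In particular, solutions are unique in backward light cones. For a solution, $\|\psi(t)\|_2$ is nonincreasing.

**Lemma 3.** A smooth solution on $D_R\cap\{t\le T\}$ satisfies, for every integer $K\ge 0$,

$$
\|\psi(t)\|_{H^K_\lambda}\le C_K\|\psi(-1)\|_{H^K_\lambda}\exp\Big(C\int_{-1}^t(1+\|\psi\|_{C^1_\lambda})^q\,dt'\Big),
$$

where $C$ is independent of $K$.

*Proof.* Let $E_a=\sum_{|\mu|=a}\lambda^{1-a}\|\partial^\mu\psi\|_2$ and $r=(1+\|\psi\|_{C^1_\lambda})^q$. For $|\mu|=a\ge1$, the difference $\partial^\mu P(\psi)-DP(\psi)\partial^\mu\psi$ is a sum of products of at most $q+1$ factors, at least two of them differentiated. Each is a product of derivatives of $(\psi,\nabla\psi)$ of total order at most $a-2$. Moser's inequality and (3) give

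$$
E_a'\le CrE_a+C_a\,r\sum_{a'<a}E_{a'} .
$$

For a small $\epsilon=\epsilon(K)$, the sum $E=\sum_{a\le K}\epsilon^aE_a$ satisfies $E'\le(C+1)rE$. Apply Gronwall's lemma. ∎

Consequently a solution in $D_R$ continues as long as it is bounded in $C^1$. Indeed, one extends it to $\mathbb R^2$ at a late time and uses the $H^2$ local theory. This justifies the bootstrap arguments below.

**Lemma 4.** For smooth $F$ on $D_R\cap\{t_0\le t\le t_1\}$,

$$
\sup_t\|F\|_{C^1_\lambda}+\Big(\lambda\int_{t_0}^{t_1}\|F\|_{C^1_\lambda}^4dt\Big)^{1/4}
\le C\Big(\|F(t_0)\|_{H^3_\lambda}+\int_{t_0}^{t_1}\|LF\|_{H^3_\lambda}dt\Big).
$$

*Proof.* For $f$ on $\mathbb R^2$ with frequencies of size $2^\nu$, the Strichartz estimate [KT] reads

$$
\|e^{\pm it|\nabla|}f\|_{L^4_tL^\infty_x}\le C2^{3\nu/4}\|f\|_2 .
$$

Diagonalising $\alpha\cdot\nabla$ and summing in $\nu$ gives $\|e^{-t\alpha\cdot\nabla}f\|_{L^4L^\infty}\le C\|f\|_{H^1}$. Now rescale to $\lambda=1$ and extend $F(t_0)$ and $LF(t)$ to $\mathbb R^2$. The claim follows from Duhamel's formula, Sobolev embedding and uniqueness in the cone. ∎

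### 2.2. The ray equation

Put $\omega_\theta=(\cos\theta,\sin\theta)$ and $\mathbf e_\theta=(\cos\frac\theta2,\sin\frac\theta2)^T$. Then

$$
(\alpha\cdot\omega_\theta)\mathbf e_\theta=\mathbf e_\theta,\qquad \Pi_\theta:=\mathbf e_\theta\mathbf e_\theta^T=\tfrac12(1+\alpha\cdot\omega_\theta).
$$

For $\xi\in\mathbb C^2$ define a real-linear map of $\mathbb C$ by

$$
B(\xi,\theta)z=\mathbf e_\theta^T\,DP(\xi)[z\mathbf e_\theta]=-i\big(h(\xi,\theta)z+b(\xi,\theta)\bar z\big).
$$

Here $h=\partial_z\partial_{\bar z}W(\xi+z\mathbf e_\theta)|_{z=0}$ is real, and $b=\partial_{\bar z}^2W(\xi+z\mathbf e_\theta)|_{z=0}$. Hence

$$
\max_{|z|=1}\big|\operatorname{Re}(\bar z\,Bz)\big|=|b|.\tag{4}
$$

The *ray equation* of a solution $\psi$ in direction $\theta$ is

$$
\dot z=B(\psi(t,t\omega_\theta),\theta)\,z,\qquad -1\le t\le0.\tag{5}
$$

Write $B_0,h_0,b_0$ for the quantities formed from $W_0$. For $\zeta\in\mathbb C$,

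$$
h_0(\zeta\xi,\theta)=|\zeta|^qh_0(\xi,\theta),\qquad b_0(\zeta\xi,\theta)=|\zeta|^{q-2}\zeta^2b_0(\xi,\theta).\tag{6}
$$

The polynomial $W_0$ has degree $1+q/2\ge2$ in $\bar\psi$. So the symmetric matrix $\partial_{\bar\psi}^2W_0(\xi)$ is nonzero for some $\xi$. For this $\xi$, the function $b_0(\xi,\cdot)$ has at most two zeros in $[0,2\pi)$. Using (6), fix distinct angles $\theta_1,\dots,\theta_8\in[0,2\pi)$ and vectors $\xi_1,\dots,\xi_8$ with

$$
b_0(\xi_j,\theta_j)=i .
$$

Write $h_j=h_0(\xi_j,\theta_j)$ and $\omega_j=\omega_{\theta_j}$.

Split the indices into two *families*, $\{1,2,3,4\}$ and $\{5,6,7,8\}$. In each family let $\zeta_j$ take the values $1,1,i,i$. The four vectors $\zeta_j\mathbf e_{\theta_j}$ of a family form a basis of $\mathbb C^2$ over $\mathbb R$. Fix $\delta_0\in(0,\frac12)$ such that any four vectors within $2\delta_0$ of these form a real basis with uniformly bounded dual basis.

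### 2.3. An oscillatory integral

For an index $l$ define

$$
s_l(t,x,\theta)=\frac{t-\omega_\theta\cdot x}{1-\omega_\theta\cdot\omega_l}.
$$

On the ray $x=t\omega_l$ we have $s_l=t$ for every $\theta\neq\theta_l$. Also $L(f(s_l)\mathbf e_\theta)=0$ for every smooth scalar function $f$.

**Lemma 5.** Fix a closed arc not containing $\theta_l$, and let $J$ be any subarc. Let $f\in C_c(\mathbb R)$ satisfy $|f|\le1$ and $|\int_{-\infty}^sf|\le1/\lambda$ for all $s$. Then

$$
\Big|\int_Jf(s_l)U(\theta)\,d\theta\Big|\le C(1+\lambda|x-t\omega_l|)^{-1/2}\Big(\sup_J|U|+\int_J|U'|\Big).
$$

*Proof.* Let $y=(y_1,y_2)$ be the components of $x-t\omega_l$ in the frame $(\omega_l,\omega_l^\perp)$. We may assume $\lambda|y|\ge1$. In the variable $p=\cot\frac{\theta-\theta_l}2$, which stays bounded,

$$
s_l=t-\tfrac12(p^2-1)y_1-py_2 .
$$

The set where $|\partial_ps_l|\le\delta|y|$ is an interval of length $O(\delta)$. Its complement consists of at most two intervals, on each of which $1/\partial_ps_l$ is monotone. Integrating by parts there gives the factor $O((\lambda\delta|y|)^{-1})$. Take $\delta=(\lambda|y|)^{-1/2}$. ∎

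## 3. Reduction to an inductive step

For a solution $\psi$ and an index $j$, put

$$
b_j(t)=|b(\psi(t,t\omega_j),\theta_j)|,\qquad g_j(t)=\exp\Big(-\int_t^0b_j\Big).
$$

By (4), a solution of (5) in direction $\theta_j$ grows at most by the factor $1/g_j(-1)$. An amplifier nearly attains this bound.

**Definition.** A smooth solution $\psi$ on $D_{1/\Lambda}$ is a *$(\Lambda,\Omega)$-amplifier* for the family $\mathcal J$ if the following hold.

* **(A1)** $|\partial_x^\mu\psi|\le\Lambda$ on $D_{1/\Lambda}$ for $|\mu|\le5$.
* **(A2)** For each $j\in\mathcal J$ we have $g_j(-1)\le e^{-\Omega}$, and (5) with $\theta=\theta_j$ has a solution $z_j$ with
$$
|z_j(-1)|\le\Lambda g_j(-1),\qquad|z_j(0)-\zeta_j|\le\delta_0 .
$$

Its *cost* is $\int_{-1}^0(1+\|\psi(t)\|_\infty)^q\,dt$.

**Proposition 6.** There are constants $C_*\ge2$, $(c_a)_{a\ge0}$ and $(\Lambda_*(k))_{k\ge1}$ with the following property. Suppose that

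$$
\Lambda\ge\Lambda_*(k),\qquad \Omega\ge0,\qquad \Theta,\Omega'\in[1,k\log\Lambda],\qquad\log\Lambda'\ge C_*\max(\log\Lambda,\Theta).
$$

Let $\psi^{\rm in}\in C^\infty(\mathbb R^2)$ be supported in $|x|\le3$, with

$$
\|\psi^{\rm in}\|_{C^a}\le c_a\Lambda^{a+1}\quad\text{for all }a.\tag{7}
$$

Assume that its solution $\psi$ is a $(\Lambda,\Omega)$-amplifier for one family, of cost at most $\Theta$.

Then there is a smooth $\varphi$, supported in $|x|\le3$, with

$$
\|\varphi\|_{C^a}\le c_ae^{-\Omega}\Lambda^{C_*(a+1)}\quad\text{for all }a,\tag{8}
$$

such that the solution with data $\psi^{\rm in}+\varphi$ is a $(\Lambda',\Omega')$-amplifier for the other family, of cost at most $C_*(\Theta+\Omega')$. The new data satisfy (7) with $\Lambda'$ in place of $\Lambda$.

We prove this in Section 4.

### 3.1. Blow-up in the plane

Let $k_0=2C_*$, and take $\Lambda_0\ge\Lambda_*(k_0^2)$ large. Choose a nondecreasing sequence $k_\nu\to\infty$ that grows so slowly that $\Lambda_*(k_{\nu+1}^2)\le\Lambda_0^{2^\nu}$ for all $\nu\ge0$. Set

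$$
\Lambda_{\nu+1}=\Lambda_\nu^{k_\nu},\qquad\Theta_\nu=\frac{\log\Lambda_{\nu+1}}{C_*},\qquad\Omega_0=0,\qquad\Omega_\nu=\frac{\log\Lambda_{\nu+1}}{2C_*^2}\quad(\nu\ge1).
$$

The numerical hypotheses of Proposition 6 hold for

$$
(k,\Lambda,\Omega,\Theta,\Lambda',\Omega')=(k_{\nu+1}^2,\Lambda_\nu,\Omega_\nu,\Theta_\nu,\Lambda_{\nu+1},\Omega_{\nu+1}).
$$

Moreover $C_*(\Theta_\nu+\Omega_{\nu+1})\le\Theta_{\nu+1}$, because $k_{\nu+1}\ge2C_*$.

Gauge invariance gives $b(0,\theta)=0$. So the zero solution is a $(\Lambda_0,0)$-amplifier of cost $1$. By induction we obtain $(\Lambda_\nu,\Omega_\nu)$-amplifiers $\psi_\nu$ for all $\nu$. Since $\Omega_\nu/\log\Lambda_\nu\to\infty$, estimate (8) shows that their data converge in every $C^a$. The limit $\psi^{\rm in}_\infty$ is smooth and supported in $|x|\le3$.

Suppose that the solution with data $\psi_\infty^{\rm in}$ existed on $[-1,0]\times\mathbb R^2$. By continuous dependence in $H^2$ and uniqueness in cones, the $\psi_\nu$ would be uniformly bounded for large $\nu$. This contradicts $\int_{-1}^0b_j\ge\Omega_\nu\to\infty$.

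Thus $\psi^{\rm in}_\infty$ has lifespan at most $1$. Its $C^a$ norms are bounded in terms of $a$, $W_0$ and a bound for the coefficients of $W$.

### 3.2. Proofs of Theorem 1 and Corollary 2

Apply Section 3.1 on $V$ to $W_\varepsilon(\psi)=\varepsilon^{1+2/q}W(\varepsilon^{-1/q}\psi)$. On $V$, these polynomials have the same top part and uniformly bounded coefficients. Shift the initial time to $0$.

The resulting planar solution also solves the $d$-dimensional equation with interaction $W_\varepsilon$, as a function independent of $x''=(x_3,\dots,x_d)$. If $d\ge3$, multiply its data by a cutoff in $x''$ equal to $1$ on $|x''|\le2$. By finite speed of propagation, the new solution agrees with the planar one at $x''=0$ as long as both exist. So the resulting data $\tilde\psi_0\in C_c^\infty(\mathbb R^d)$ have lifespan at most $1$. They are bounded in each $H^s$, uniformly in $\varepsilon$. The data $\psi_0(x)=\varepsilon^{-1/q}\tilde\psi_0(x/\varepsilon)$ prove Theorem 1.

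Corollary 2(a) is the case $V=\mathbb C^2$.

For (b), the Hermitian involution $\Sigma=i\alpha_0\alpha_1\alpha_2$ commutes with $\alpha_0,\alpha_1,\alpha_2$ and anticommutes with $\alpha_j$ for $j\ge3$. Take a joint eigenvector $v$ of $\Sigma$ and $\alpha_0$, and let $V=\operatorname{span}(v,\alpha_1v)$. Then $\alpha_0,\alpha_1,\alpha_2$ preserve $V$ and act on it as Pauli matrices, up to sign. For $\psi\in V$,

$$
\psi^*\alpha_j\psi=0\quad(j\ge3),\qquad \sum_{j=0}^2(\psi^*\alpha_j\psi)^2=|\psi|^4 .
$$

Hence each nonlinearity in (2) preserves $V$, and $W_1|_V\ne0$. Theorem 1 applies.

For density, add a distant translate of $\psi_0$ to any given $C_c^\infty$ data. The sum has lifespan at most $\varepsilon$ by finite speed of propagation. Let $\varepsilon\to0$. ∎

## 4. Proof of Proposition 6

The index $j$ runs over the given family, and $l$ over the other one.

### 4.1. Parameters

Let $\kappa$ be a large constant, and put

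$$
M=\Lambda^\kappa,\quad N=M^{8q+2},\quad R=N^{-2q},\quad\lambda=N/R,\quad\tau=M^2R,\quad\vartheta=\Lambda^{-q-2}.
$$

We work on $D_R\subset D_{1/\Lambda}$.

We write $X\lesssim Y$ for $X\le CY$, and $X\preceq Y$ for $X\le\Lambda^CY$. In both cases $C$ is independent of $\kappa$, $k$ and $\Lambda$, provided $\Lambda$ is large in terms of $\kappa$ and $k$. For example, $\Omega'\preceq1$ and $\log\lambda\preceq1$.

Only finitely many exponents $C$ occur. We fix $\kappa$, independently of $k$, so large that $\Lambda^C\le M^{1/8}$ for all of them.

### 4.2. The new wave

**Polarisations.** For $|\theta-\theta_j|\le\vartheta$, let $z_j(t,\theta)$ solve (5) with $z_j(-1,\theta)=z_j(-1)$. By (A1), the coefficient in (5) and its first five $\theta$-derivatives are $O(\Lambda^q)$. Since $\Lambda^q\vartheta\le1$, (4) shows that the propagator from $t'$ to $t\ge t'$ has norm $\lesssim g_j(t)/g_j(t')$. Differentiating (5) in $\theta$ and using (A2), we get

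$$
|\partial_\theta^az_j(t,\theta)|\lesssim\Lambda^{1+aq}g_j(t),\qquad a\le5.\tag{9}
$$

In particular $|z_j(0,\theta)-\zeta_j|\le\delta_0+C/\Lambda$.

Let $\chi_j\ge0$ be a fixed bump function rescaled to $|\theta-\theta_j|<\vartheta$, with integral $1$. The vectors

$$
\mathbf v_j=\int\chi_j(\theta)z_j(0,\theta)\mathbf e_\theta\,d\theta
$$

lie within $2\delta_0$ of $\zeta_j\mathbf e_{\theta_j}$. They therefore form a real basis of $\mathbb C^2$ with bounded dual basis.

**Profiles.** Fix a nonzero $\chi\in C_c^\infty((-2,-1))$ with $0\le\chi\le1$. Define

$$
\gamma(s)=A\chi(s/R)\cos(\lambda s),\qquad\Gamma(s)=\int_s^0\gamma^q,\qquad f_l(s)=\gamma(s)\,\zeta_le^{ih_l\Gamma(s)}\xi_l,
$$

where $A>0$ is chosen so that $\int_{\mathbb R}\gamma^q=\Omega'+1$. Since $\lambda R=N$ is large,

$$
1\le A^qR\lesssim\Omega',\qquad N^2\le A\preceq N^2,\qquad A^q\preceq\lambda/N.\tag{10}
$$

Expand $f_l=\sum_jf_{lj}\mathbf v_j$ with *real* functions $f_{lj}$. They are supported in $[-2R,-R]$ and satisfy

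$$
|f_{lj}^{(a)}|\le C_aA\lambda^a\quad(a\ge0),\qquad\Big|\int_{-\infty}^sf_{lj}\Big|\lesssim A\Omega'/\lambda.\tag{11}
$$

The first bound uses $A^q\le\lambda$. The second follows by integrating $\cos(\lambda s)$ by parts, since $\chi(s/R)e^{ih_l\Gamma(s)}$ has total variation $O(\Omega')$.

**The wave.** Set

$$
w(t,x)=\sum_{l,j}\int f_{lj}\big(s_l(t,x,\theta)\big)\,\chi_j(\theta)z_j(t,\theta)\mathbf e_\theta\,d\theta.\tag{12}
$$

Let $\varphi$ be $w(-1,\cdot)$ multiplied by a fixed cutoff, equal to $1$ on $|x|\le2$ and supported in $|x|\le3$. By (A2), (11) and $\Lambda A\le\lambda$,

$$
\|\varphi\|_{C^a}\le c_ae^{-\Omega}\lambda^{a+1}.
$$

This defines the constants $c_a$, without any use of (7). For $C_*$ large it gives (8), and also (7) for the new data. Let $\psi'$ be the solution with data $\psi^{\rm in}+\varphi$.

### 4.3. Support and residual

Define the tubes

$$
T_j=\{(t,x)\in D_R:\ t-\omega_\theta\cdot x\ge-4R\text{ for some }|\theta-\theta_j|\le\vartheta\}.
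$$

In $D_R$, the terms of (12) with index $j$ are supported in $T_j$. If a point of $D_R$ lies outside all the tubes, so does its backward light cone. Hence $\psi'-\psi$ is also supported in $\bigcup_jT_j$.

If $(t,x)\in D_R$ and $t-\omega_\theta\cdot x\ge-4R$, then

$$
-4R\le t+|x|\le R,\qquad|x-t\omega_\theta|^2\le R^2+10R|t|.\tag{13}
$$

So there is a constant $C_0$ such that for $t\le-C_0R$ the tubes are disjoint, and on them $|x|\simeq|t|$ and $|x-t\omega_l|\gtrsim|t|$.

Let $\theta(x)$ be the angle of $-x/|x|$, and put $\Pi=\Pi_{\theta(x)}$. The operator

$$
\mathcal O=x_1\partial_2-x_2\partial_1+\tfrac12\alpha_1\alpha_2
$$

commutes with $L$. We write $Z^I$ for a product of $|I|$ operators from $\{\lambda^{-1}\partial_1,\lambda^{-1}\partial_2,N^{-1}\mathcal O\}$. Put

$$
\mathcal R=Lw-DP(\psi)w,\qquad\beta(t)=A(R/|t|)^{1/2}.
$$

By (10),

$$
\int_{-1}^{-\tau}\beta^q\,dt\le A^qR\log(1/\tau)\preceq1.\tag{14}
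$$

**Lemma 7.** On $T_j\cap\{t\le-\tau\}$, for $|I|\le4$,

$$
|Z^Iw|+|Z^I\mathcal R|\preceq g_j\beta N^{-1/2},\qquad
|\Pi Z^I\mathcal R|\preceq g_j\beta N^{-1/2}\big(\sqrt{R/|t|}+N^{-1}\big).
$$

*Proof.* Write $\mathcal I[f,U]=\int f(s_l)U(t,x,\theta)\,d\theta$. On $T_j$, the wave $w$ is the sum over $l$ of $\mathcal I[f_{lj},\chi_jz_j\mathbf e_\theta]$. Since $f_{lj}$ is real, it commutes with $DP(\psi)$. So $\mathcal R$ is the sum over $l$ of $\mathcal I[f_{lj},U]$, with

$$
U=\chi_j\big(\partial_tz_j\,\mathbf e_\theta-DP(\psi(t,x))[z_j\mathbf e_\theta]\big).\tag{15}
$$

By (A1), (5) and (9), both amplitudes and their $(x,\theta)$-derivatives of order at most $5$ are $\preceq g_j$.

Let $c(\theta)=(1-\omega_\theta\cdot\omega_l)^{-1}$. Then $(x_1\partial_2-x_2\partial_1+\partial_\theta)s_l=(c'/c)s_l$. Integrating by parts in $\theta$ for the second identity, we have for any amplitude $U$ supported in the window

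$$
\begin{aligned}
\lambda^{-1}\partial_{x_r}\mathcal I[f,U]&=\mathcal I[\lambda^{-1}f',-c\,(\omega_\theta)_rU]+\lambda^{-1}\mathcal I[f,\partial_{x_r}U],\\
N^{-1}\mathcal O\,\mathcal I[f,U]&=\mathcal I[(s/R)\lambda^{-1}f',(c'/c)U]+N^{-1}\mathcal I[f,(\partial_\theta+\mathcal O)U].
\end{aligned}
$$

Therefore

$$
Z^I\mathcal I[f_{lj},U]=\mathcal I[\tilde f,\tilde c\,U]+N^{-1}\sum\mathcal I[\hat f,\hat U].
$$

Here $\tilde c(\theta)$ is a fixed smooth scalar function, and $|\hat U|+|\partial_\theta\hat U|\preceq g_j$. The profiles $\tilde f,\hat f$ are bounded combinations of the functions $(s/R)^{a'}\lambda^{-a}f_{lj}^{(a)}$ with $a,a'\le4$. By (11) and integration by parts, they are $\preceq A$ and their primitives are $\preceq A/\lambda$. Since $A(\lambda|t|)^{-1/2}=\beta N^{-1/2}$, Lemma 5 gives the first estimate.

For the second estimate it remains to treat $\Pi\,\mathcal I[\tilde f,\tilde cU]$, with $U$ as in (15). By (5),

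$$
\Pi_\theta U=\chi_j\Pi_\theta\big(DP(\psi(t,t\omega_\theta))-DP(\psi(t,x))\big)[z_j\mathbf e_\theta].
$$

By (13), the integration is confined to an arc $J$ on which $|x-t\omega_\theta|\lesssim\sqrt{R|t|}$ and $|\theta-\theta(x)|\lesssim\sqrt{R/|t|}$. Hence

$$
\sup_J|\Pi U|+\int_J|\partial_\theta U|\,d\theta\preceq g_j\sqrt{R/|t|}.
$$

Apply Lemma 5 on $J$. ∎

### 4.4. Amplification: $-1\le t\le-\tau$

**Lemma 8.** The solution $\psi'$ exists on $D_R\cap\{t\le-\tau\}$. With $y=\psi'-\psi-w$,

$$
\|y(-\tau)\|_2\preceq A/\lambda,\qquad\int_{-1}^{-\tau}(1+\|\psi'\|_{C^1_\lambda})^q\,dt\lesssim\Theta.\tag{16}
$$

*Proof.* We have $y(-1)=0$ and

$$
Ly=DP(\psi)y+\mathcal S-\mathcal R,\qquad\mathcal S=P(\psi+w+y)-P(\psi)-DP(\psi)(w+y).
$$

The tubes are disjoint, so we treat each $T_j$ separately. We set $w,y,\mathcal S,\mathcal R$ equal to zero on the other tubes; they remain smooth.

**Norms.** For $\sigma\in S^1$ put

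$$
\rho_\sigma(x)=\big(1+M^2\big|x/|x|-\sigma\big|^2\big)^{-1/2},\qquad\|F\|_*=\sup_\sigma\|\rho_\sigma F\|_2 .
$$

For $F$ supported in the tube,

$$
\begin{gathered}
\|F\|_*\lesssim(R|t|/M)^{1/2}\|F\|_\infty,\qquad\|F\|_2\lesssim M^{1/2}\|F\|_*,\\
\|F\|_\infty\lesssim(\lambda N/|t|)^{1/2}\sum_{|I|\le2}\|Z^IF\|_* .
\end{gathered}\tag{17}
$$

The first bound follows from (13), and the second by integrating $\|\rho_\sigma F\|_2^2$ in $\sigma$. The third is the one-dimensional Sobolev inequality, applied in each variable on a polar rectangle of radial size $1/\lambda$ and angular size $1/N\le1/M$.

**Bootstrap.** Let

$$
Q=AR(MN)^{-1/2},\qquad X(t)=\sup_{t'\le t}\ g_j(t')^{-1}\sum_{|I|\le4}\|Z^Iy(t')\|_* .
$$

By Lemma 7 and (17), for $|I|\le4$,

$$
\|Z^Iw\|_*+\|Z^I\mathcal R\|_*\preceq g_jQ,\qquad\|\Pi Z^I\mathcal R\|_*\preceq g_jQ\big(\sqrt{R/|t|}+N^{-1}\big).\tag{18}
$$

Assume $X\le M^{1/4}QN^{-1/2}$. Since $g_j\le1$, (17) and Lemma 7 give

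$$
\sum_{|I|\le2}|Z^Iy|+\sum_{|I|\le4}|Z^Iw|\lesssim\beta M^{-1/4}.\tag{19}
$$

For $|I|\le4$, the function $F=Z^Iy$ solves

$$
LF=DP(\psi)F+G-Z^I\mathcal R,\qquad G=[Z^I,DP(\psi)]y+Z^I\mathcal S .
$$

By (A1), the commutator term has $\|\cdot\|_*$-norm $\preceq N^{-1}g_jX$.

Up to a factor $\Lambda^C$, the term $Z^I\mathcal S$ is bounded by a sum of products of between $2$ and $q+1$ factors. Each factor is a $Z$-derivative of $w$ or $y$, and the total order is at most $4$.

* If all factors come from $w$, use (18) for one of them and Lemma 7 for the others.
* Otherwise put the $y$-factor of highest order in $\|\cdot\|_*$, and use (19) for the others.

This gives

$$
\|G\|_*\preceq g_j(1+\beta^q)\big(QN^{-1/2}+M^{-1/4}X\big).\tag{20}
$$

**The energy estimate.** Write $u=\Pi F$ and $v=F-u$, and put

$$
\varpi=\rho_\sigma^2\,e^{-(t+|x|)/R},\qquad E=\int\varpi|F|^2dx .
$$

On the tube, $\varpi\simeq\rho_\sigma^2$ by (13). We have $1+\alpha\cdot x/|x|=2(1-\Pi)$. The vector $\nabla\log\rho_\sigma$ is perpendicular to $x$ and has size $O(M/|t|)$. So $\alpha\cdot\nabla\log\rho_\sigma$ interchanges the ranges of $\Pi$ and $1-\Pi$. Dropping the favourable boundary flux, we obtain

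$$
\tfrac12E'\le\int\varpi\Big(-\frac{|v|^2}R+\frac{CM}{|t|}|u||v|+\operatorname{Re}\langle LF,F\rangle\Big)dx .
$$

By (4), (A1) and (13),

$$
\begin{aligned}
\operatorname{Re}\langle DP(\psi)F,F\rangle&\le|b(\psi(t,x),\theta(x))|\,|u|^2+C\Lambda^q|F||v|\\
&\le\Big(b_j(t)+C\Lambda^q\big(\vartheta+\sqrt{R/|t|}\big)\Big)|F|^2+C\Lambda^q|F||v| .
\end{aligned}
$$

Also $|\langle Z^I\mathcal R,F\rangle|\le|\Pi Z^I\mathcal R||F|+|Z^I\mathcal R||v|$. By Young's inequality, $-|v|^2/R$ absorbs the three terms that are linear in $|v|$. Thus

$$
\tfrac12E'\le(b_j+\ell)E+CE^{1/2}\big(\|G\|_*+\|\Pi Z^I\mathcal R\|_*\big)+CR\|Z^I\mathcal R\|_*^2,
$$

where

$$
\ell(t)=C\big(\Lambda^q\vartheta+\Lambda^q\sqrt{R/|t|}+\Lambda^{2q}R+M^2R/t^2\big),\qquad\int_{-1}^{-\tau}\ell\,dt\lesssim1 .
$$

Since $g_j'=b_jg_j$, dividing $E$ by $g_j^2$ removes the term $b_jE$ exactly. Integrate using (14), (18), (20) and $R\le1/N$. Taking the supremum over $\sigma$ and summing over $I$ gives

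$$
X^2\preceq X\big(QN^{-1/2}+M^{-1/4}X\big)+Q^2/N .
$$

Hence $X\preceq QN^{-1/2}$, which closes the bootstrap.

Finally, (17) gives $\|y(-\tau)\|_2\preceq M^{1/2}QN^{-1/2}=A/\lambda$. The second bound in (16) follows from (19), (14), (A1) and the bound on the cost of $\psi$. ∎

### 4.5. Focusing: $-\tau\le t\le0$

Let $\Psi=\sum_l\Psi_l$ be given by (12) with $z_j(t,\theta)$ replaced by $z_j(0,\theta)$. Then $L\Psi=0$. Since $s_l=t$ on the $l$-th ray,

$$
\Psi_l(t,t\omega_l)=\sum_jf_{lj}(t)\mathbf v_j=f_l(t).\tag{21}
$$

From $|z_j(0,\theta)|\le2$, (11) and Lemma 5,

$$
|\partial_x^\mu\Psi|\le C_\mu A\lambda^{|\mu|},\qquad|\Psi_l|+\lambda^{-1}|\nabla\Psi_l|\preceq A(1+\lambda|x-t\omega_l|)^{-1/2}.\tag{22}
$$

By (10),

$$
A^q\int_{-1}^0(1+\lambda|t|)^{-q/2}dt\preceq1/N.\tag{23}
$$

For $t\ge-C_0R$ use the first bound in (22). For $t\le-C_0R$ use the second, recalling that $|x-t\omega_l|\gtrsim|t|$ on the tubes. This gives

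$$
\int_{-\tau}^0\|\Psi\|_{C^1_\lambda}^q\,dt\lesssim\Omega'.\tag{24}
$$

Since $q+1>2$, the second bound in (22) also gives

$$
\big\||\Psi(t)|^{q+1}\big\|_2\preceq A^{q+1}/\lambda.\tag{25}
$$

**Lemma 9.** The solution $\psi'$ exists on all of $D_R$. With $\eta=\psi'-\Psi$,

$$
\int_{-\tau}^0\|\eta\|_{C^1_\lambda}^q\,dt\preceq M^{-q},\qquad\int_{-1}^0(1+\|\psi'\|_{C^1_\lambda})^q\,dt\lesssim\Theta+\Omega'.\tag{26}
$$

Moreover $|\partial_x^\mu\psi'|\le\lambda^8$ on $D_R$ for $|\mu|\le5$.

*Proof.* At $t=-\tau$ we have $\eta=\psi+(w-\Psi)+y$, on a disc of radius at most $2\tau$. By (5) and (9), $|w-\Psi|\preceq A\tau$ there. Since $\lambda\tau\le N^2\le A$ and $\lambda\tau^2\le1$, Lemma 8 yields

$$
\lambda\|\eta(-\tau)\|_2\preceq\lambda\tau+A\lambda\tau^2+A\preceq A .
$$

Put

$$
Y(t)=\lambda\|\eta(-\tau)\|_2+\lambda\int_{-\tau}^t\|P(\psi')\|_2\,dt' .
$$

As $L\eta=P(\psi')$, (3) gives $\lambda\|\eta(t)\|_2\le Y(t)$. We make the bootstrap assumptions

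$$
Y(t)\le M^3A,\qquad\int_{-\tau}^t\|\eta\|_{C^1_\lambda}^q\,dt'\le1 .
$$

**Recovering derivatives.** By (16), (24) and the bootstrap,

$$
\int_{-1}^t(1+\|\psi'\|_{C^1_\lambda})^q\,dt'\lesssim\Theta+\Omega'\le2k\log\Lambda.\tag{27}
$$

The data satisfy $\|\psi'(-1)\|_{H^K_\lambda}\le C_K\lambda^2$ for all $K$. Apply Lemma 3, (22), and the algebra property of $H^K_\lambda$ for $K\ge2$. Each $F\in\{\psi',P(\psi'),\eta\}$ then satisfies

$$
\|F\|_{H^K_\lambda}\le C_K\Lambda^{K_0}
$$

at all times up to $t$, where the integer $K_0=K_0(k,\kappa)$ is *independent of $K$*.

Take $K=K_0+8$. By enlarging $\Lambda_*(k)$, we may assume that the constants $C_K$ are at most $\Lambda$. Interpolation gives

$$
\|F\|_{H^7_\lambda}\le C_K\big(\Lambda^7\|F\|_{H^0_\lambda}+\Lambda^{7-K}\|F\|_{H^K_\lambda}\big)\preceq\lambda\|F\|_2+1.\tag{28}
$$

The exponent implicit in (28) does not depend on $k$ or $\kappa$.

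**Closing the bootstrap.** By Lemma 4 and (28),

$$
\sup_{[-\tau,t]}\|\eta\|_{C^1_\lambda}+\Big(\lambda\int_{-\tau}^t\|\eta\|_{C^1_\lambda}^4dt'\Big)^{1/4}\preceq Y(t)+1\preceq M^3A .
$$

We have $(\tau/\lambda)^{1/2}=MRN^{-1/2}$. The Cauchy–Schwarz inequality and (10) give

$$
\int_{-\tau}^t\|\eta\|_{C^1_\lambda}^q\,dt'\preceq(\tau/\lambda)^{1/2}(M^3A)^q\preceq M^{3q+1}N^{-1/2}=M^{-q}.
$$

Next, $|P(\psi')|\lesssim1+|\Psi|^{q+1}+|\eta|^{q+1}$. So (25) gives

$$
Y\preceq A+\lambda\tau^2+\tau A^{q+1}+M^{-q}Y\preceq M^2A+M^{-q}Y,
$$

and therefore $Y\preceq M^2A$. Both bootstrap assumptions are improved. Thus $\psi'$ exists on $D_R$ and satisfies (26).

Finally, $\|\psi'(t)\|_2\le\|\psi'(-1)\|_2\lesssim\lambda$. For $|\mu|\le5$ and $-1\le t\le0$, Sobolev embedding and (28) give

$$
|\partial_x^\mu\psi'|\lesssim\lambda^5\|\psi'\|_{H^7_\lambda}\preceq\lambda^7 .\qquad∎
$$

### 4.6. The new solution is an amplifier

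Take $C_*$ so large that $\Lambda'\ge\lambda^8$. Then $D_{1/\Lambda'}\subset D_R$, and Lemma 9 gives (A1) and the bound on the cost. It remains to prove (A2) for each $l$. From now on $b_l$ and $g_l$ refer to $\psi'$.

**The model equation.** On $[-\tau,0]$ put $B^0(t)=B_0(f_l(t),\theta_l)$. By (6) and $b_0(\xi_l,\theta_l)=i$,

$$
B^0(t)z=\gamma^q\big(-ih_lz+\zeta_l^2e^{2ih_l\Gamma}\bar z\big).
$$

Since $\Gamma'=-\gamma^q$, the function

$$
z^0(t)=\zeta_l\,e^{(ih_l-1)\Gamma(t)}
$$

solves $\dot z^0=B^0z^0$. It grows at the rate $\gamma^q$, the largest allowed by (4). Also $z^0(0)=\zeta_l$ and $|z^0(-\tau)|=e^{-\Omega'-1}$.

**The true equation.** Put $B(t)=B(\psi'(t,t\omega_l),\theta_l)$. By (21),

$$
\psi'(t,t\omega_l)-f_l(t)=\eta(t,t\omega_l)+\sum_{l'\ne l}\Psi_{l'}(t,t\omega_l).
$$

By (22), (23) and (26), this function has norm $\preceq M^{-1}$ in $L^q(-\tau,0)$. Also $\|f_l\|_{L^q}\preceq1$. For $\xi,\xi'\in\mathbb C^2$,

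$$
\|B(\xi,\theta)-B_0(\xi',\theta)\|\lesssim(|\xi|+|\xi'|)^{q-1}|\xi-\xi'|+1+|\xi|^{q-2}.
$$

Hölder's inequality therefore gives

$$
\delta:=\int_{-\tau}^0\|B-B^0\|\,dt\preceq M^{-1}+\tau^{2/q}\preceq M^{-1}.
$$

Let $z_l$ solve $\dot z_l=Bz_l$ on $[-1,0]$ with $z_l(-\tau)=z^0(-\tau)$. By (4), the function $\Delta=e^{\Gamma}|z_l-z^0|$ satisfies $\Delta'\le\|B-B^0\|(\Delta+1)$ on $[-\tau,0]$. Hence

$$
|z_l(0)-\zeta_l|\le e^\delta-1\le\delta_0 .
$$

Again by (4), $|b_l-\gamma^q|\le\|B-B^0\|$ on $[-\tau,0]$. So

$$
\Big|\int_{-\tau}^0b_l\,dt-(\Omega'+1)\Big|\le\delta\le1,
$$

and in particular $g_l(-1)\le e^{-\Omega'}$.

Finally, apply (4) backward in time on $[-1,-\tau]$. Using $b_l\lesssim(1+\|\psi'\|_\infty)^q$ and (16),

$$
\frac{|z_l(-1)|}{g_l(-1)}\le|z_l(-\tau)|\exp\Big(\int_{-\tau}^0b_l+2\int_{-1}^{-\tau}b_l\Big)\le e^{1+C\Theta}\le\Lambda'
$$

when $C_*$ is large. This proves (A2), and completes the proofs of Proposition 6 and Theorem 1. ∎

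## References

[A] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, *Invent. Math.* 145 (2001).

[B] J. N. Brittingham, Focus waves modes in homogeneous Maxwell's equations: transverse electric mode, *J. Appl. Phys.* 54 (1983).

[BC] N. Bournaveas, T. Candy, Global well-posedness for the massless cubic Dirac equation, *Int. Math. Res. Not.* (2016).

[BH] I. Bejenaru, S. Herr, The cubic Dirac equation: small initial data in $H^1(\mathbb R^3)$, *Comm. Math. Phys.* 335 (2015); and in $H^{1/2}(\mathbb R^2)$, *ibid.* 343 (2016).

[CH] T. Candy, S. Herr, On the Majorana condition for nonlinear Dirac systems, *Ann. Inst. H. Poincaré C* 35 (2018).

[CHN] T. Candy, S. Herr, K. Nakanishi, Global existence and scattering of large solutions of the cubic Dirac equation, arXiv:2611.27672.

[CM] D. Córdoba, L. Martínez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, preprint (2024).

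[Da] M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.

[De] V. Delgado, Global solutions of the Cauchy problem for the (classical) coupled Maxwell–Dirac and other nonlinear Dirac equations in one space dimension, *Proc. Amer. Math. Soc.* 69 (1978).

[DLZ] S. Dong, K. Li, J. Zhao, Cubic Dirac equations with a class of large data, arXiv:2312.07880.

[DO] P. D'Ancona, M. Okamoto, Blowup and ill-posedness results for a Dirac equation without gauge invariance, *Evol. Equ. Control Theory* 5 (2016).

[H] H. Huh, Global solutions to Gross–Neveu equation, *Lett. Math. Phys.* 103 (2013).

[HMM] S. Herr, C. Maulén, C. Muñoz, Decay of solutions of nonlinear Dirac equations, arXiv:2503.05410; the 2D case, arXiv:2602.00599.

[HP] H. Huh, D. E. Pelinovsky, Nonexistence of self-similar blowup for the nonlinear Dirac equations in (1+1) dimensions, arXiv:1810.10365.

[KT] M. Keel, T. Tao, Endpoint Strichartz estimates, *Amer. J. Math.* 120 (1998).

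[O] OpenAI, Finite time blowup for the Euler equation, preprint (2026).

[T] S. I. Trapasso, Time-frequency analysis of the Dirac equation, arXiv preprint (2019).

[Z] F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
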